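\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{On the number of generators of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the derived subgroup of the topological full group of a minimal faithful $\Z^d$-subshift is generated by an involution and an element of order three, and has infinite spread. More generally, the alternating full group of any minimal expansive groupoid needs exactly $\lfloor c\rfloor+1$ generators, where $c$ is a topological version of cost. The examples include groups of interval exchanges and the Penrose tiling group.
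\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to determine how many elements are needed to generate the simple groups that come from topological full groups. We write $\rk G$ for the least number of generators of a group $G$. The group has \emph{infinite spread} if for any non-trivial $f_1,\ldots,f_k\in G$ there is one element $h$ such that $\langle f_i,h\rangle=G$ for all $i$. If for each $k$ the element $h$ can always be found in one fixed conjugacy class, then $G$ has \emph{infinite uniform spread}. Every finite simple group is $2$-generated, and each of its non-trivial elements belongs to a generating pair, see \cite{BGH} and the references there. A finitely generated infinite simple group need not be $2$-generated, \cite{Guba}.

Matui, \cite{Mat06}, proved that the commutator subgroup of the topological full group of an infinite minimal $\Z$-subshift is simple and finitely generated. Juschenko and Monod, \cite{JM}, proved that it is amenable. Chornyi, Juschenko and Nekrashevych, \cite{CJN}, extended finite generation to minimal $\Z^d$-subshifts, and Nekrashevych, \cite{Nek}, to the alternating full groups $\A(\G)$ of expansive groupoids with infinite orbits. In these results the size of the generating set depends on the system.

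Uniform bounds are known for the \emph{vigorous} groups, a class modelled on Thompson's group $V$. Bleak, Elliott and Hyde, \cite{BEH}, showed that finitely generated simple vigorous groups are $2$-generated. Bleak, Donoven, Harper and Hyde, \cite{BDHH}, showed that the orders of the generators can be prescribed, and that every non-trivial element belongs to a generating pair. A vigorous group preserves no probability measure, so these theorems do not apply to any action of $\Z^d$. We prove the following.

\begin{theorem}\label{main}
Consider a minimal faithful action of $\Z^d$ on a Cantor set which is conjugate to a subshift, and let $D$ be the commutator subgroup of $[[\Z^d]]$.
\begin{enumerate}
\item For all $m\ge2$ and $n\ge3$, the group $D$ is generated by an element of order $m$ and an element of order $n$. In particular, $\rk D=2$.
\item The group $D$ has infinite spread.
\item If $D\le H\le[[\Z^d]]$, then $\rk H=\max\{2,\rk H/D\}$.
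\end{enumerate}
The same is true for every free minimal subshift over an infinite finitely generated amenable group.
\end{theorem}

For $d=1$ this gives infinite simple amenable quotients of $\mathrm{PSL}_2(\Z)$. The bound $2$ does not hold for all the groups $\A(\G)$. The exact answer is given by a number $\cost(\G)\ge1$, introduced in Definition~\ref{def:cost}. If $\G$ has comparison and an invariant measure, this number is given by Gaboriau's formula for cost, \cite{Gab}, with clopen graphings and with the maximum taken over all invariant measures (Proposition~\ref{pr:cost}).

\begin{theorem}\label{th:rank}
Let $\G$ be a minimal expansive groupoid of germs on a Cantor set.
\begin{enumerate}
\item We have $\rk\A(\G)=\lfloor\cost(\G)\rfloor+1$.
\item If integers $n_1,\ldots,n_m\ge2$ satisfy $\sum_i(1-1/n_i)>\cost(\G)$, then $\A(\G)$ is generated by $m$ elements of orders $n_1,\ldots,n_m$. The converse holds if $\G$ is principal and has comparison.
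\end{enumerate}
\end{theorem}

For example, a free minimal subshift over the free group $F_n$ with an invariant measure gives a simple group of rank exactly $n+1$. Simple groups of prescribed rank were constructed by other means in \cite{OT}.

\begin{theorem}\label{th:spread}
Let $\G$ be a minimal expansive groupoid of germs with comparison.
\begin{enumerate}
\item Suppose that $\cost(\G)=1$. Then for any non-trivial elements $f_1,\ldots,f_k$ of the full group, every coset of $\A(\G)$ contains an element $h$ such that $\langle f_i,h\rangle\ge\A(\G)$ for all $i$.
\item If $\G$ has no invariant probability measure, then $\cost(\G)=1$, and $h$ can be found in an $\A(\G)$-conjugacy class depending only on $k$ and the coset.
\item If $\cost(\G)>1$, then some non-trivial element of $\A(\G)$ belongs to no generating pair.
\end{enumerate}
\end{theorem}

Part (2) implies that all finitely generated simple vigorous groups, $V$ among them, have infinite uniform spread. This answers Question~13 of \cite{BDHH}, whose authors mention ongoing work on it.

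Theorem~\ref{th:rank}(1) is a topological counterpart of the theorem of Le Ma\^itre, \cite{LM}, that the full group of an ergodic measure-preserving equivalence relation $R$ has topological rank $\lfloor\mathrm{Cost}(R)\rfloor+1$. Earlier bounds in that setting are in \cite{KT,Mat13}. We use several known ideas. Storing several elements in one, by means of disjoint supports and coprime orders, appears in \cite{LM,BEH}. Lemma~\ref{lem:gen} is a version of the arguments with $3$-cycles in \cite{CJN,Nek}. Lemmas~\ref{lem:induce} and~\ref{lem:prune}(1) are clopen forms of Gaboriau's induction. Section~\ref{s:orders} uses coset diagrams in the manner of Higman and Conder, \cite{Con}.

In the last section we discuss examples. We do not know whether the groups $D$ of Theorem~\ref{main} have infinite \emph{uniform} spread.

\section{A finite generating set of the alternating group}

Throughout, $X$ is a Cantor set and $\G$ is a minimal expansive \'etale groupoid of germs on $X$, not necessarily Hausdorff. Let us recall the terms. A \emph{bisection} is a homeomorphism between clopen subsets of $X$ whose germs all belong to $\G$. A family of bisections \emph{generates} $\G$ if its germs do. \emph{Minimal} means that all orbits are dense. \emph{Expansive} means that there is a finite set of bisections such that the products of these bisections and their inverses, seen as sets of germs, form a basis of topology of $\G$. The groupoid of germs of a subshift over a finitely generated group is expansive: take the generators of the group and the identity maps of the one-letter cylinders.

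A point is \emph{regular} if every bisection fixing it is the identity near it. Regular points exist, \cite[Proposition~2.1]{Nek}, and form a union of orbits. The groupoid is \emph{principal} if all points are regular.

A \emph{tower} $B\times\Omega$ consists of a non-empty clopen set $B$, a finite set $\Omega$, and bisections $\iota_\omega$, $\omega\in\Omega$, with domain $B$ and pairwise disjoint ranges $B_\omega$. We write $(b,\omega)$ for $\iota_\omega(b)$. The number $|\Omega|$ is the \emph{height}, the sets $B_\omega$ are the \emph{levels}, the maps $\iota_{\omega'}\iota_\omega^{-1}$ are the \emph{level maps}, and the sets $\{b\}\times\Omega$ are the \emph{columns}. Replacing $B$ by a clopen subset gives a \emph{restriction} of the tower. Finitely many germs with a common source and distinct ranges extend to a tower with arbitrarily small levels. In particular, every non-empty clopen set contains towers of all heights.

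For a non-empty clopen set $U$, let $\F(U)$ be the group of bisections $U\to U$, extended identically to $X$. Permutations of $\Omega$ act on a tower $B\times\Omega$ by level maps. Let $\A(U)$ be the normal subgroup of $\F(U)$ generated by the groups $\Alt(\Omega)$ of all towers in $U$. The full group of $\G$ is $\F=\F(X)$, and $\A=\A(X)=\A(\G)$. By \cite[Theorems~1.1 and~1.2]{Nek}, the alternating group of a minimal expansive groupoid of germs is simple and finitely generated.

A \emph{castle} on $U$ is a finite family of towers whose levels partition $U$. If $U$ is not mentioned, then $U=X$. We \emph{refine} a castle by cutting its towers into restrictions. A \emph{base} of a castle is a union of one level from each tower. Given a castle $\K$ and a second castle on its base, we get a \emph{coarsening} of $\K$ by joining the columns of $\K$ whose base points lie in one column of the second castle. A \emph{retraction} is a map $\pi:U\to Y$, where $Y\subset U$ are non-empty clopen sets, which is the identity on $Y$ and is a bisection on each piece of a finite clopen partition of $U$.

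\begin{lemma}\label{lem:castle}
\begin{enumerate}
\item A retraction onto $Y$ extends to any larger clopen set. Its fibres are the columns of a castle with base $Y$, and its germs are germs of level maps.
\item For every $n\ge1$, every non-empty clopen set $U$ carries a castle with at most one tower of height $n$, at most one of height $n+1$, and no others. In particular, every castle has coarsenings with all heights arbitrarily large.
\item For every non-empty clopen set $Y$, the restriction $\G|_Y$ is minimal and expansive. Hence $\A(Y)$ is simple and finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The extension exists by minimality and compactness. Let $T_0=\mathrm{id}_Y$, $T_1,\ldots,T_r$ be the pieces of the retraction. On each atom of the partition of $Y$ generated by their ranges, those maps $T_j^{-1}$ that are defined there form a tower.

(2) Take a tower of height $n^2$ in $U$, and extend its projection onto one level to a retraction of $U$. We get a castle with all heights at least $n^2$. Every such height is a sum of terms $n$ and $n+1$. Divide the sets of levels accordingly, and unite the towers of equal height.

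(3) Minimality is clear. Let $T_0=\mathrm{id}_Y,\ldots,T_r$ be the pieces of a retraction $X\to Y$, and let $\mathcal S$ be a symmetric finite set witnessing expansivity. A germ of $\G|_Y$ contained in a product $S_1\cdots S_n$ of elements of $\mathcal S$ is contained in a restriction of this product of the form
\[(T_0S_1T_{j_1}^{-1})(T_{j_1}S_2T_{j_2}^{-1})\cdots(T_{j_{n-1}}S_nT_0^{-1}).\]
So the bisections $T_iST_j^{-1}$, $S\in\mathcal S$, witness expansivity of $\G|_Y$.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $\mathcal T$ be a family of towers of heights at least $4$ in a clopen set $U$, whose level maps generate $\G|_U$. Then $\A(U)$ is generated by the alternating groups of the restrictions of these towers.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group that they generate, and fix $x\in U$. Write $r(e)$ for the range of a germ $e$. A \emph{frame} is a finite set $E$ of germs of $\G|_U$ with source $x$ and distinct ranges. It extends to a tower $B\times E$, where $B$ is a neighbourhood of $x$. Call $E$ \emph{good} if, for small enough $B$, the alternating groups of all restrictions of this tower lie in $\Gamma$. Subsets of good frames are good. We have two further rules.

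(a) If good frames $E,E'$ with at least three elements each intersect, and $E\cup E'$ is a frame, then $E\cup E'$ is good. Indeed, $\Alt(E)$ and $\Alt(E')$ generate $\Alt(E\cup E')$.

(b) Let $\{e,p,q\}$ be good. Let $C$ be a three-point subset of a column of a tower in $\mathcal T$, with $r(e)\in C$ and $r(p),r(q)\notin C$. If $\gamma$ is the germ of the level map from $r(e)$ to another point of $C$, then $\{\gamma e,p,q\}$ is good. To see this, conjugate by a $3$-cycle of a small restriction of the tower.

The point $x$ lies in a tower of $\mathcal T$, so its unit germ $1_x$ lies in a good frame $E$ with $|E|\ge4$. The orbit of $x$ in $U$ is infinite, hence some germ $\gamma$ of a level map takes a point $r(e)\in r(E)$ out of $r(E)$. Choose $C$ containing both ends of $\gamma$. It contains at most two points of $r(E)$, so (b) and (a) show that $E\cup\{\gamma e\}$ is good. Thus $1_x$ lies in arbitrarily large good frames.

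Let $\{e_1,e_2,e_3\}$ be any frame. Write each $e_i$ as a product of germs of level maps, and for each non-unit factor choose a set $C$ containing its ends. There is a good frame $\{1_x,p,q\}$ with $r(p),r(q)$ outside all these sets. By (b), the frames $\{e_i,p,q\}$ are good, and by (a), so is their union. Hence all frames with three elements are good, for every $x$. By compactness, every tower of height $3$ in $U$ can be cut into restrictions whose $3$-cycles lie in $\Gamma$. So $\Gamma=\A(U)$.
\end{proof}

\begin{corollary}\label{cor:union}
\begin{enumerate}
\item If clopen sets $U,V$ intersect, then $\A(U)$ and $\A(V)$ generate $\A(U\cup V)$.
\item Let $S\subset\F$ be a finite set with $sU\cap U\ne\emptyset$ for all $s\in S$. If the union $W$ of the $\langle S\rangle$-translates of $U$ is clopen, then $\A(W)\le\langle S,\A(U)\rangle$.
\end{enumerate}
\end{corollary}

\begin{proof}
Every germ of $\G|_{U\cup V}$ factors through a point of $U\cap V$ different from its ends. So Lemma~\ref{lem:gen} applies to the family of towers of height $4$ contained in $U$ or in $V$, which gives (1). For (2), note that $gU$ meets $gs^{\pm1}U$, and that finitely many translates cover $W$. Apply (1) repeatedly.
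\end{proof}

A \emph{graphing} $\Phi$ is a finite family of bisections. Let $\deg_\Phi(x)$ be the number of its members defined at $x$. For a function $f$ and a finite set $C$ we write $f(C)=\sum_{x\in C}f(x)$. A pair $(\K,\Phi)$ of a castle and a graphing is \emph{generating} if the level maps of $\K$ together with $\Phi$ generate $\G$.

\begin{definition}\label{def:cost}
A number $\lambda\ge0$ is \emph{admissible} if there is a generating pair $(\K,\Phi)$ with $\deg_\Phi(C)\le\lambda|C|$ for every column $C$ of $\K$. We set
\[\cost(\G)=1+\inf\{\lambda\;:\;\lambda\text{ is admissible}\}.\]
\end{definition}

The cost is finite by expansivity. The conditions on $(\K,\Phi)$ persist when $\K$ is refined or coarsened.

\begin{lemma}\label{lem:induce}
Let $(\K,\Phi)$ be a generating pair, and let $Y$ be a clopen set meeting every column. Then $\G|_Y$ has a generating pair $(\K_Y,\Psi)$ whose columns are the sets $C\cap Y$, and such that $\deg_\Psi(C\cap Y)=\deg_\Phi(C)$.
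\end{lemma}

\begin{proof}
Refine $\K$ so that $Y$ is a union of levels, and let $\K_Y$ consist of these levels. Choose a retraction $\pi:X\to Y$ which is a level map on each level. Cut the members of $\Phi$ into pieces whose domains and ranges each lie in one level. Let $\Psi$ consist of the maps $\pi\phi(\pi|_{\mathrm{dom}\,\phi})^{-1}$, where $\phi$ runs through the pieces. Conjugation by the germs of $\pi$ is a homomorphism of $\G$ onto $\G|_Y$, and it takes the old generators to the new ones.
\end{proof}

We first bound the rank up to an additive constant.

\begin{proposition}\label{pr:weak}
Let $k\ge1$ be an integer. If there is a generating pair $(\K,\Phi)$ such that $|C|\ge4$ and $\deg_\Phi(C)\le k(|C|-3)$ for all columns, then $\rk\A\le k+2$.
\end{proposition}

\begin{proof}
Refine $\K$ so that the domains of the members of $\Phi$ are unions of levels. In each tower single out three levels $L_0,L_1,L_2$, and call the others \emph{free}. Let $Y$ be the union of the levels $L_0$, and let $\pi:X\to Y$ be the projection along the columns.

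Consider, in one tower, the pairs $(L,\phi)$, where $\phi\in\Phi$ and $L$ is a level in the domain of $\phi$. By hypothesis, we can assign to them distinct pairs $(L',i)$, where $L'$ is a free level of this tower and $1\le i\le k$. Define $\pi_i$ on $L'$ as $\pi\phi\tau$, where $\tau:L'\to L$ is the level map. Do this in all towers, and let $\pi_i$ be the identity on $Y$. We get retractions $\pi_1,\ldots,\pi_k$ of clopen sets onto $Y$, whose germs generate $\G$ together with $\K$.

Whenever $\pi_i^{-1}(y)$ has even size, add to it the point of $L_1$ in the column of $y$, setting $\pi_i=\pi$ there. Now the castle of $\pi_i$ has odd heights. Let $g_i\in\A$ permute cyclically the levels of each of its towers. The germs of $\pi_i$ are germs of powers of $g_i$, and $g_i$ is the identity on the levels $L_2$. If $\tau$ is the level map of $\K$ from $L$ to $L_2$, then $g_i=(g_i\tau^{-1}g_i^{-1})\tau$ on $L$. Therefore the level maps of the castles $\K,g_1\K,\ldots,g_k\K$ generate $\G$.

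By Lemma~\ref{lem:gen}, the group $\A$ is generated by $g_1,\ldots,g_k$ and the alternating groups of restrictions of towers of $\K$. Finitely many restrictions suffice, since $\A$ is finitely generated. Their groups lie in $\prod_j\Alt(\Omega_j)$, where $B_j\times\Omega_j$ are the towers of some refinement of $\K$. Apply Lemma~\ref{lem:castle}(2) to the sets $B_j$, with rapidly increasing values of $n$. This gives a coarsening whose towers have pairwise distinct heights, all at least $5$. The product $P$ of their alternating groups contains $\prod_j\Alt(\Omega_j)$. It is a product of pairwise non-isomorphic non-abelian simple groups, each generated by two elements, so $P$ is generated by two elements. Finally, $\A=\langle P,g_1,\ldots,g_k\rangle$.
\end{proof}

\section{Generators of prescribed orders}\label{s:orders}

Fix integers $n_1,\ldots,n_m\ge2$ such that $c=\sum_i(1-1/n_i)>1$. We will find a tall tower $Y\times\Omega$ covering most of $X$, and store generators of $\A(Y)$ in the handles of a coset diagram on $\Omega$. The next lemma provides the diagram. Permutations are composed from right to left.

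\begin{lemma}\label{lem:diagram}
For every $\epsilon>0$ there are a finite set $\Omega$ and even permutations $x_1,\ldots,x_m$ of $\Omega$, generating a transitive group, such that:
\begin{enumerate}
\item all cycles of $x_i$ have length $n_i$;
\item the product $u=x_1\cdots x_m$ has at most $\epsilon|\Omega|$ cycles;
\item there are points $\omega_0,\omega_1$ such that $u\omega_0=\omega_0$, and $\omega_0$, $\omega_1$, $x_1\omega_1$ lie in three different cycles of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Lambda=\langle y_1,\ldots,y_m\mid y_i^{n_i}\rangle$ is virtually free, hence residually finite. As $c>1$, it is neither cyclic nor dihedral. Normal forms show that $v=y_1\cdots y_m$ has infinite order and does not commute with $y_1^{-1}vy_1=y_2\cdots y_my_1$. Choose a free normal subgroup $\Lambda_0$ of finite index, modulo which these two elements still do not commute and $v$ has order greater than $1/\epsilon$. Let $\Omega$ be the quotient of $\Lambda$ by the subgroup generated by the squares of the elements of $\Lambda_0$. Let $\Lambda$ act on $\Omega$ by left multiplication. Each $y_i$ has an even number of cycles, all of length $n_i$, so it is an even permutation.

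Let $\tau$ be the transposition of the points $1$ and $v$ of $\Omega$. Put $x_1=\tau y_1\tau$, and $x_i=y_i$ for $i>1$. Then
\[u=(1\;\;v)\,(y_1\;\;y_1v)\,v.\]
The cycles $\langle v\rangle$, $\langle v\rangle y_1$, $\langle v\rangle y_1v$ of $v$ are distinct, because $y_1vy_1^{-1}$ does not commute with $v$ in $\Omega$. The first transposition splits the fixed point $1$ off the first cycle, and the second one joins the other two cycles. So $u$ has as many cycles as $v$, which gives (2). We have $x_1(v)=y_1$ and $x_1(1)=y_1v$. Hence (3) holds for $\omega_0=1$ and $\omega_1=v$.

Since $x_1(1)$ and $x_1(v)$ lie in one cycle of $u$, the orbit of $1$ under $\langle x_1,\ldots,x_m\rangle$ contains $v$. This orbit is therefore invariant under $\tau$, hence under all $y_i$, and equals $\Omega$.
\end{proof}

\begin{proposition}\label{pr:orders}
If $c>\cost(\G)$, then $\A$ is generated by elements $h_1,\ldots,h_m$ of orders $n_1,\ldots,n_m$.
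\end{proposition}

\begin{proof}
Choose an admissible $\lambda$ and $\epsilon>0$ with $\lambda+2\epsilon\le c-1$. Take $\Omega$ from Lemma~\ref{lem:diagram}. Let $N=|\Omega|$, and let $b$ be the number of cycles of $u$, so that $3\le b\le\epsilon N$.

\emph{Step 1: the tower.} Put $k=\lfloor\lambda N\rfloor+1$, and let $(\K,\Phi)$ witness that $\lambda$ is admissible. Write the height of each tower as $qN+r$ with $1\le r\le N$. After coarsening $\K$, we may assume that always $q>N$ and $\lambda N(q+1)\le k(q-3)$. In each tower, arrange $qN$ levels in $N$ groups of $q$ levels, indexed by $\Omega$, and match the groups by level maps. This gives a decomposition
\[X=(Y\times\Omega)\sqcup Z,\]
where $Y$ consists of one group from each tower, and $Z\ne\emptyset$ consists of the remaining levels. Since $r<q$, there is an involution $s\in\F$ which exchanges $Z$ with a proper subset $Z'$ of $Y_{\omega_1}$ and is the identity elsewhere. By Lemma~\ref{lem:induce} and Proposition~\ref{pr:weak}, applied to $\G|_Y$, we have
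\begin{equation}\label{eq:rk}
\rk\A(Y)\le k+2\le\lambda N+3.
\end{equation}

\emph{Step 2: the surface.} Let $\Theta$ be the bipartite graph whose vertices are the points of $\Omega$ and, separately for each $i$, the cycles of $x_i$. For all $\omega$ and $i$ it has an edge $(\omega,i)$ joining $\omega$ to its $x_i$-cycle. The graph is connected. Applying $x_i$ to $\omega$ corresponds to a path of length two from $\omega$ to $x_i\omega$. So each cycle of $u$ defines a closed path, which we call a \emph{face}.

The faces together cross each edge once in each direction, and their corners at any vertex form a single cycle. Gluing discs along them gives a closed orientable surface. Its genus $\ell$ satisfies $2-2\ell=N+\sum_iN/n_i-mN+b$, hence
\[2\ell-2=N(c-1)-b\ge\lambda N+\epsilon N\ge\lambda N+3.\]
The graph $\Theta$ is a deformation retract of this surface punctured at the centres of the discs. Therefore
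\[\pi_1(\Theta,\omega_0)=\Bigl\langle a_1,a_1',\ldots,a_\ell,a_\ell',z_0,\ldots,z_{b-1}\Bigm|\prod_j[a_j,a_j']\,z_0\cdots z_{b-1}=1\Bigr\rangle,\]
where the $z_j$ are conjugate to the faces up to orientation, and $z_0$ corresponds to the cycle $\{\omega_0\}$. The generators other than $z_0$ form a free basis.

Define an epimorphism $\theta:\pi_1(\Theta,\omega_0)\to\A(Y)$ as follows. Send $z_1,\ldots,z_{b-1}$ to $1$. Send the elements $a_j,a_j'$ with $j<\ell$ onto a generating set, which is possible by~\eqref{eq:rk}. Let $\kappa$ be the image of $\prod_{j<\ell}[a_j,a_j']$. Choose distinct points $p_0,\ldots,p_{N!}$ of one orbit in $Y$. Take a tower in $Y$ with a column containing all the points $p_j$, $\kappa^{-1}p_j$ and five more. Some even permutation $\sigma$ of its levels satisfies $\sigma p_j=\kappa^{-1}p_{j+1}$ for all $j<N!$. Every element of an alternating group of degree at least $5$ is a commutator, so we can choose the images of $a_\ell,a_\ell'$ to have commutator $\sigma$. Then $\theta(z_0)^{-1}=\kappa\sigma$ maps $p_j$ to $p_{j+1}$. Hence $\theta(z_0)^{N!}\ne1$.

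\emph{Step 3: the generators.} Label the edges, oriented away from $\Omega$, by elements $t_{\omega,i}\in\A(Y)$. The \emph{holonomy} of a path is the product of the labels along it, from right to left, where a label is inverted if its edge is crossed backwards. Using a spanning tree, we choose the labels so that the holonomy of loops at $\omega_0$ is $\theta$. Define $g_i$ to be the identity on $Z$, and put
\[g_i(y,\omega)=(t_{x_i\omega,i}^{-1}\,t_{\omega,i}\,y,\;x_i\omega).\]
This element is conjugate in $\F$ to the even permutation $x_i$ of the levels. So it belongs to $\A$ and has order $n_i$. Set
\[h_1=sg_1s,\qquad h_i=g_i\ \text{ for } i>1,\qquad\Gamma=\langle h_1,\ldots,h_m\rangle\le\A.\]

We claim that for every path in $\Theta$ from $\omega\in\Omega$ to $\omega'\in\Omega$, some element of $\Gamma$ maps $Y_\omega$ to $Y_{\omega'}$ by the holonomy of this path. The edge $(\omega_1,1)$ is crossed once by the face of the $u$-cycle of $\omega_1$, and once by the face of the $u$-cycle of $x_1\omega_1$. These faces are different and have trivial holonomy. Going around one of them, we may assume that our path avoids $(\omega_1,1)$. It remains to consider a path of length two from $\omega$ to $x_i^j\omega$ through their $x_i$-cycle. Its holonomy is realized by $g_i^j$, and $h_i^j=g_i^j$ on $Y_\omega$, since for $i=1$ neither end of the path is $\omega_1$. This proves the claim.

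\emph{Step 4: an element supported on one level.} The product $g=g_1\cdots g_m$ permutes the levels as $u$ does, and its first return map to a level is the holonomy of the corresponding face. So $g$ acts on $Y_{\omega_0}$ as a conjugate of $\theta(z_0)^{\pm1}$. Each of its other orbits in $Y\times\Omega$ meets every level of one $u$-cycle exactly once. We have
\[h=h_1\cdots h_m=s\cdot(g_1sg_1^{-1})\cdot g,\]
where the middle factor exchanges $Z$ with $g_1Z'\subset Y_{x_1\omega_1}$. For $z\in Z$, the union of $\{z\}$ and the $g$-orbits of $sz$ and $g_1sz$ has at most $N$ points. It is invariant under all three factors, because $\omega_1$ and $x_1\omega_1$ lie in different $u$-cycles. Outside these unions $h=g$. It follows that $h^{N!}$ is the identity outside $Y_{\omega_0}$, and is a non-trivial element of $\A(Y_{\omega_0})$.

\emph{Step 5.} By the claim of Step 3, the stabilizer of $Y_{\omega_0}$ in $\Gamma$ induces on it every element of $\A(Y_{\omega_0})$. This group is simple, so Step 4 gives $\A(Y_{\omega_0})\le\Gamma$. By the claim again, all levels are $\Gamma$-translates of each other, so $\A(Y_\omega)\le\Gamma$ for all $\omega$.

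The element $h_1$ maps the level indexed by $x_1^{-1}\omega_1$ onto $Z\cup(Y_{\omega_1}\setminus Z')$, and this set meets $Y_{\omega_1}$. By Corollary~\ref{cor:union}(1), we get $\A(U)\le\Gamma$ for $U=Z\cup Y_{\omega_1}$. Each generator fixes a point of $U$: the element $h_1$ fixes $Z'$, and the others fix $Z$. The $\Gamma$-translates of $U$ cover $X$. Hence $\Gamma=\A$, by Corollary~\ref{cor:union}(2).
\end{proof}

\section{Cost and the number of generators}

A graphing $\Phi$ defines a graph on $X$, with an edge from $x$ to $\phi(x)$ for every $\phi\in\Phi$ defined at $x$. Loops and multiple edges are allowed. If $\Phi$ generates $\G$, then the connected components are the orbits.

\begin{lemma}\label{lem:prune}
Let $\Phi$ be a graphing generating $\G$.
\begin{enumerate}
\item For every non-empty clopen set $Y$ there is a generating pair $(\K,\Phi')$ such that $Y$ is a base of $\K$, every point lies in the column of a nearest point of $Y$, and $\deg_{\Phi'}(C)=\deg_\Phi(C)-|C|+1$ for all columns.
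\item If the graph has a cycle in a regular orbit, then $\Phi$ still generates $\G$ after a suitable non-empty clopen set is removed from the domain of one of its members.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The distance to $Y$ in the graph is finite and locally constant. For each $x\notin Y$ choose an edge leading one step nearer to $Y$, so that its label $\phi^{\pm1}$ depends continuously on $x$. Following these edges gives a retraction onto $Y$, hence a castle. Each column $C$ contains $|C|-1$ chosen edges, and their germs are germs of level maps. Delete these edges from $\Phi$.

(2) Let the edge from $x$ to $\phi(x)$ lie on a simple cycle. The rest of the cycle gives a word $w$ in $\Phi^{\pm1}$ with $w(x)=\phi(x)$. By regularity, $w=\phi$ on a clopen neighbourhood $U$ of $x$. If $U$ is small, then the paths of $w$ starting in $U$ use no edge of $\phi|_U$. So $\phi|_U$ can be removed.
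\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rank}(1)]
If $m>\cost(\G)$, then Proposition~\ref{pr:orders} with large $n_i$ gives $\rk\A\le m$. Conversely, let $\A=\langle g_1,\ldots,g_m\rangle$. We have to show that $\cost(\G)<m$.

A germ with distinct ends is a germ of a $3$-cycle, and every germ is a product of two such germs. So the graphing $(g_1,\ldots,g_m)$ generates $\G$. Its graph on a regular orbit is not a tree. Indeed, otherwise $\A$ would act freely on this orbit, whereas a $3$-cycle with small support fixes points of it. By Lemma~\ref{lem:prune}(2), there is a generating graphing $\Phi$ with $\deg_\Phi\le m$ everywhere and $\deg_\Phi\le m-1$ on a non-empty clopen set $U$.

Choose a regular point $x\in U$ and a word $w$ in $\Phi^{\pm1}$, of length $l$, with $w(x)\in U\setminus\{x\}$. Let $Y\subset U$ be a clopen neighbourhood of $x$ with $w(Y)\subset U\setminus Y$. By regularity, we can take $Y$ so small that every word of length at most $2l$ either is the identity on $Y$ or maps no point of $Y$ into $Y$. Then distinct points of $Y$ are at distance greater than $2l$. In the castle of Lemma~\ref{lem:prune}(1), the column of $y\in Y$ therefore contains two points $y,w(y)$ of $U$. Hence $\deg_{\Phi'}(C)\le(m-1)|C|-1$ for all columns. The heights are bounded, so some $\lambda<m-1$ is admissible.
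\end{proof}

Let $\M$ be the compact set of $\G$-invariant Borel probability measures on $X$. By minimality, the measures of a non-empty clopen set are bounded away from zero. We say that $\G$ has \emph{comparison} if, for all non-empty clopen sets $U,V$ with $\mu(U)<\mu(V)$ for every $\mu\in\M$, there is a bisection from $U$ into $V$. If $\M=\emptyset$, this is required for all $U$ and $V$.

\begin{lemma}\label{lem:balance}
Suppose that $\G$ has comparison and $\M\ne\emptyset$. Let $f:X\to\Z$ be a continuous function with $\int f\,d\mu<0$ for all $\mu\in\M$. Then every castle has a coarsening such that $f(C)\le0$ for all columns $C$.
\end{lemma}

\begin{proof}
Let $Y$ be a base of the castle. For $y\in Y$, let $\bar f(y)$ be the sum of $f$ over the column of $y$, and write $\bar f=\bar f_+-\bar f_-$ for the decomposition into positive and negative parts. Let $J=\max|\bar f|$, and let $L$ be a large multiple of $J!$. By Lemma~\ref{lem:castle}(2), each non-empty set $\{\bar f=j\}$ carries a castle with heights $L/j-1$ and $L/j$ if $j>0$, with heights $L/|j|$ and $L/|j|+1$ if $j<0$, and with height $1$ if $j=0$.

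In the resulting coarsening, the positive column sums lie in $[L-J,L]$, and the negative ones in $[-L-J,-L]$. Let $B_+$ and $B_-$ be the corresponding parts of its base. Then
\[\mu(B_+)\le\frac1{L-J}\int_Y\bar f_+\,d\mu,\qquad\mu(B_-)\ge\frac1{L+J}\int_Y\bar f_-\,d\mu.\]
The integrals $\int_Y\bar f\,d\mu=\int f\,d\mu$ are negative and bounded away from zero. So for large $L$ we have $\mu(B_+)<\mu(B_-)$ for all $\mu$. Take a bisection from $B_+$ into $B_-$, and use it to join each positive column to a negative one.
\end{proof}

\begin{proposition}\label{pr:cost}
\begin{enumerate}
\item If $\M\ne\emptyset$, then
\[\cost(\G)\ge\inf_\Phi\,\max_{\mu\in\M}\int\deg_\Phi\,d\mu,\]
where $\Phi$ runs through the graphings generating $\G$. Equality holds if $\G$ has comparison.
\item If $\G$ has comparison and $\M=\emptyset$, then $\cost(\G)=1$.
\item If $\G$ has comparison and $\cost(\G)=1$, then $\cost(\G|_Y)=1$ for every non-empty clopen set $Y$.
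\end{enumerate}
\end{proposition}

\begin{proof}
(1) The level maps of a castle are generated by a graphing of degree at most $1$, which gives the inequality. Suppose that $\G$ has comparison, that $\Phi$ generates $\G$, and that $\int\deg_\Phi d\mu<1+\lambda$ for all $\mu$, with $\lambda$ rational. Apply Lemma~\ref{lem:prune}(1) to a level $Y$ of a tall tower. Then $\int\deg_{\Phi'}d\mu=\int\deg_\Phi d\mu-1+\mu(Y)<\lambda$ for all $\mu$. Lemma~\ref{lem:balance}, applied to a positive integer multiple of $\deg_{\Phi'}-\lambda$, shows that $\lambda$ is admissible.

(2) Let $\G$ be generated by a graphing of degree at most $k$. Take a tower of height $n$. By comparison, we can restrict it so that one of its levels $B$ is the image of $X$ under a bisection. Then $\G|_B$ is generated by a graphing of degree at most $k$. Extend the projection of the tower onto $B$ to a retraction of $X$. Its castle has heights at least $n$, so $k/n$ is admissible.

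(3) If $\M=\emptyset$, then (2) applies to $\G|_Y$. Otherwise, fix an integer $r$ with $\mu(Y)>1/r$ for all $\mu$. By Lemma~\ref{lem:balance} for $f=1-r\mathbf 1_Y$, every castle has a coarsening with $|C|\le r|C\cap Y|$ for all columns. By Lemma~\ref{lem:induce}, if $\lambda$ is admissible for $\G$, then $r\lambda$ is admissible for $\G|_Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rank}(2)]
The first assertion is Proposition~\ref{pr:orders}. Let $\G$ be principal with comparison, and let $\A$ be generated by elements $g_i$ of orders $n_i$. Put $c=\sum_i(1-1/n_i)$. Since $\A$ is neither cyclic nor dihedral, $c>1$. By Proposition~\ref{pr:cost}(2), we may assume that $\M\ne\emptyset$.

By principality, the length of the $\langle g_i\rangle$-orbit of a point is locally constant, so some clopen set $B_i$ meets each such orbit exactly once. The restrictions of the $g_i$ to the sets $X\setminus B_i$ form a generating graphing $\Phi$, and $\int\deg_\Phi d\mu=\sum_i(1-\mu(B_i))\le c$. If some $g_i$ has an orbit shorter than $n_i$, then this inequality is strict for all $\mu$. Otherwise, a non-trivial reduced word in the free product of the groups $\langle g_i\rangle$ defines non-backtracking paths of positive length in the graph of $\Phi$. As $\A$ does not act freely, this graph has a cycle, and Lemma~\ref{lem:prune}(2) makes the inequality strict for all $\mu$. In both cases $\cost(\G)<c$, by Proposition~\ref{pr:cost}(1).
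\end{proof}

\section{Generating pairs containing given elements}

In this section $\G$ has comparison. A \emph{transposition} is the element exchanging the levels of a tower of height $2$.

\begin{lemma}\label{lem:coset}
For every non-empty clopen set $U$ we have $\F=\A\cdot\F(U)$.
\end{lemma}

\begin{proof}
The subgroup $\A\cdot\F(U)$ contains all transpositions. Indeed, a tower of height $2$ can be cut into restrictions, each of which extends to a tower of height $4$ with the two new levels in $U$, and double transpositions lie in $\A$. So it is enough to bring any $g\in\F$ into $\F(U)$ by multiplying it by transpositions.

Suppose that $\M=\emptyset$. We may assume that $g$ is the identity on a non-empty clopen set $V\subset U$. If it is not the identity on $U$, choose $V\subset U$ disjoint from $gV$, and multiply $g$ by the transposition defined by $g|_V$. Now conjugate $g$ by a transposition moving $X\setminus V$ into $V$.

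Suppose that $\M\ne\emptyset$. The levels of a castle on $X\setminus U$ with large heights give a partition $V_1,\ldots,V_r$ with $2\mu(V_j)<\mu(U)$ for all $\mu$. Assume that $g$ is the identity on $V_1,\ldots,V_{j-1}$. By comparison, there is a transposition $\tau_1$ exchanging $gV_j$ with a subset of $U\setminus gV_j$. Let $\tau_2$ be the transposition defined by $\tau_1g|_{V_j}$. Then $\tau_2\tau_1g$ is the identity on $V_1,\ldots,V_j$, and we finish by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spread}]
Suppose that $\cost(\G)=1$, and fix $k$ and a coset of $\A$. Let $\Omega^*$ consist of $5k$ symbols $a_i,b_i,c_i,d_i,e_i$, where $1\le i\le k$. Let $\Omega_1$, $\Omega_2$, $\Omega_3$ be the three cycles of the permutation
\[\sigma=(a_1\,\ldots\,a_k)(b_1\,\ldots\,b_k\;c_1\,\ldots\,c_k)(d_1\,\ldots\,d_k),\]
and let $\Omega$ be their union. Consider any tower $Y\times\Omega^*$, and put $R=X\setminus(Y\times\Omega)$.

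\emph{Step 1: the element $h$.} Take a tower of height $2k$ with two levels inside each set $Y_{e_i}$. Extend its projection onto one level to a retraction of $R$. Let $h_0\in\F(R)$ permute cyclically the levels of each tower of the resulting castle, so that the two levels chosen in $Y_{e_i}$ are consecutive. Then $h_0$ has finite order $n$, each of its orbits in $R$ meets every $Y_{e_i}$, and $h_0Y_{e_i}\cap Y_{e_i}\ne\emptyset$.

Put $M=2kn$, and choose distinct primes $p,q$ not dividing $M$. By Propositions~\ref{pr:cost}(3) and~\ref{pr:orders}, the group $\A(Y)$ is generated by elements $\alpha,\beta$ of orders $p,q$. Let $h'$ act as $h_0$ on $R$, and put
\[h'(y,\omega)=\begin{cases}(\alpha y,\sigma\omega)&\text{if }\omega\in\Omega_1,\\(\beta y,\sigma\omega)&\text{if }\omega\in\Omega_2,\\(y,\sigma\omega)&\text{if }\omega\in\Omega_3.\end{cases}\]
By Lemma~\ref{lem:coset}, there is $\gamma\in\F(Y_{d_1})$ such that $h=h'\gamma$ lies in the given coset. The element $h^M$ preserves each level $Y_\omega$, $\omega\in\Omega$, and is the identity on $R$.

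\emph{Step 2: adapted towers.} We say that the tower is \emph{adapted} to $f_1,\ldots,f_k$ if for all $i,j$ the following conditions hold.
\begin{enumerate}
\item[(i)] The element $f_i$ acts on $Y_{a_i}$ and $Y_{c_i}$ as the level maps to $Y_{b_i}$ and $Y_{e_i}$, respectively. Also, $f_iY_{d_i}\subset R$ and $f_iR\cap R\ne\emptyset$.
\item[(ii)] Either $f_i$ acts on $Y_{a_j}$ as the level map to $Y_{b_j}$, or $f_iY_{a_j}$ is disjoint from $Y\times(\Omega_2\cup\Omega_3)$.
\item[(iii)] Either $f_i$ is the identity on $Y_{d_j}$, or $f_iY_{d_j}\subset R$.
\end{enumerate}
Restrictions of an adapted tower are adapted.

Adapted towers exist for all non-trivial $f_1,\ldots,f_k$. Indeed, each $f_i$ moves infinitely many points of a regular orbit. So we can choose in this orbit, one after another, $3k$ disjoint pairs of distinct points
\[(a_i,\;b_i=f_ia_i),\qquad(c_i,\;e_i=f_ic_i),\qquad(d_i,\;f_id_i),\]
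such that no $f_j$ maps a point of one pair to a point of another. Take a tower with the column $\{a_i,b_i,c_i,d_i,e_i\}_{i=1}^k$ and small levels. If $f_j$ maps a point of this column into the column, then by regularity it acts on the corresponding level as a level map. Otherwise it moves this level off the tower. This gives (i)--(iii), the condition $f_iR\cap R\ne\emptyset$ being clear for small levels.

\emph{Step 3: generation.} Let the tower be adapted. Fix $i$, and put $f=f_i$, $\Gamma=\langle f,h\rangle$,
\[v=fh^{Mq}f^{-1},\qquad w=h^{Mp}.\]
The element $v$ preserves each set $fY_\omega$, $\omega\in\Omega_1\cup\Omega_3$, and is the identity outside them. The element $w$ preserves each set $Y_\omega$, $\omega\in\Omega_2\cup\Omega_3$, and is the identity outside them. By (ii) and (iii), a set of the first family and a set of the second are disjoint or equal, and there are two kinds of common sets. On a level $Y_{d_j}$ fixed pointwise by $f$, both $v$ and $w$ act as powers of $h^M$. On the levels $Y_{b_j}$, where $j$ runs through $J=\{j:fY_{a_j}=Y_{b_j}\}$, they act as $\alpha^{Mq}$ and $\beta^{Mp}$, which generate the perfect group $\A(Y)$. Note that $i\in J$. Thus the commutator subgroup $\Delta$ of $\langle v,w\rangle$ is the copy of $\A(Y)$ acting diagonally on the levels $Y_{b_j}$, $j\in J$, and identically elsewhere.

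Let $j_0=\max J$ and $t=\max J-\min J$. The group $h^t\Delta h^{-t}$ is supported on the levels indexed by $\sigma^tb_j$, $j\in J$. It preserves each of them and induces $\A(Y)$ on it. Since $\Omega_2$ is a cycle of length $2k$, the only level it shares with $\Delta$ is $Y_{b_{j_0}}$. Therefore $[\Delta,h^t\Delta h^{-t}]=\A(Y_{b_{j_0}})$.

Conjugating by a power of $h$ and then by $f$, we get $\A(Y_{e_i})\le\Gamma$. Corollary~\ref{cor:union}(2) for $S=\{h\}$ gives $\A(R)\le\Gamma$. By (i), the union of the $\Gamma$-translates of $R$ contains $Y_{c_i}$ and $Y_{d_i}$. So it contains $Y\times(\Omega_2\cup\Omega_3)$, hence $Y_{a_i}=f^{-1}Y_{b_i}$, and hence all of $X$. Corollary~\ref{cor:union}(2) for $S=\{f,h\}$ gives $\A\le\Gamma$. This proves (1).

\emph{Proof of} (2). The cost is $1$ by Proposition~\ref{pr:cost}(2). Fix a tower $Y\times\Omega^*$ whose union of levels $U$ is not $X$, and construct $h$ as in Step 1. Given $f_1,\ldots,f_k$, take an adapted tower $Y'\times\Omega^*$, with union of levels $V$. Restricting it and using comparison, we may assume that $U\cup V\ne X$ and that $Y'$ is the image of $Y$ under a bisection. This gives a bisection $\phi:U\to V$ respecting the tower structures.

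Factor $\phi$ as $U\to W\to V$, where $W$ is a proper clopen subset of $X\setminus(U\cup V)$. Each factor is a bisection between disjoint sets which do not cover $X$, so by comparison it extends to a $3$-cycle. Hence $\phi$ extends to an element $g\in\A$. The fixed tower is adapted to the elements $g^{-1}f_ig$, and Step 3 gives $\langle f_i,ghg^{-1}\rangle\ge\A$ for all $i$.

\emph{Proof of} (3). Here $\M\ne\emptyset$ by (2). Choose a non-empty clopen set $U$ with $\max_\mu\mu(U)<\cost(\G)-1$, and a non-trivial $f\in\A(U)$. If $\langle f,h\rangle=\A$, then the graphing $(h,f|_U)$ generates $\G$. This contradicts Proposition~\ref{pr:cost}(1).
\end{proof}

A free action of a group $G$ on $X$ is \emph{almost finite} if for every finite set $S\subset G$ and every $\epsilon>0$ there is a castle with $|SC\setminus C|\le\epsilon|C|$ for all columns. Free actions of $\Z^d$ are almost finite, \cite[Lemma~6.3]{Mat12}. So are free actions of all countably infinite amenable groups, by the theorem of Glasner and Liu, \cite{GL}, which builds on \cite{KS}. The groupoid of a minimal almost finite action has comparison, \cite[Lemma~6.7]{Mat12}. For such a groupoid, $\A$ is the commutator subgroup of $\F$, by \cite[Theorem~4.7]{Mat15} and \cite[Section~4]{Nek}.

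\begin{proof}[Proof of Theorem~\ref{main}]
A minimal faithful action of $\Z^d$ is free, \cite[Lemma~3]{CJN}. So in all cases we have a free almost finite action, and its groupoid is minimal, expansive, has comparison, and satisfies $\A=D$.

Let $S$ be a finite generating set of the acting group, and take a castle as above. Restrict each $s\in S$ to the clopen set of points that it moves out of their columns. By freeness, we get a generating pair $(\K,\Phi)$, and $\deg_\Phi(C)\le|S|\epsilon|C|$. Hence the cost is $1$. Now (1) follows from Theorem~\ref{th:rank}, since $2-1/m-1/n>1$, and (2) follows from Theorem~\ref{th:spread}(1).

In (3), the lower bound is clear. Suppose that $g_1D,\ldots,g_rD$ generate $H/D$, where $r\ge2$. We may assume that $g_1\ne1$. By Theorem~\ref{th:spread}(1), we can choose the representative $g_2$ so that $\langle g_1,g_2\rangle\ge D$. Then $g_1,\ldots,g_r$ generate $H$.
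\end{proof}

\section{Interval exchanges, Penrose tilings and other examples}

Let $H\cong\Z^d$, $d\ge1$, be a subgroup of $\mathbb R/\Z$, and let $IET_H$ be the group of interval exchange transformations with breakpoints in $H$. It is the topological full group of a minimal $\Z^d$-subshift, see \cite[Section~3]{CJN}. By Lacourte's theorem, \cite{Lac}, its abelianization is the second skew-symmetric power of the preimage of $H$ in $\mathbb R$, that is, $\Z^{d(d+1)/2}\oplus(\Z/2\Z)^{d+1}$. Theorem~\ref{main} gives the following.

\begin{corollary}
The derived subgroup of $IET_H$ is generated by an involution and an element of order three, and has infinite spread. The group $IET_H$ itself has rank $(d+1)(d+2)/2$.
\end{corollary}

The Penrose tiling group $\mathcal P$ is identified in \cite[Section~4]{CJN} with the topological full group of a free minimal action of $\Z^2\oplus\Z/5\Z$. Its groupoid is expansive, see \cite{Nek}. So the proof of Theorem~\ref{main} applies to it.

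\begin{corollary}
The derived subgroup of $\mathcal P$ is generated by an involution and an element of order three, and has infinite spread.
\end{corollary}

The free group $F_n$ has free minimal subshifts with an invariant measure, for example the uniquely ergodic Toeplitz subshifts of \cite{CCG}.

\begin{corollary}
If $\G$ is the groupoid of a free minimal $F_n$-subshift with an invariant probability measure, then $\rk\A(\G)=n+1$.
\end{corollary}

\begin{proof}
Every free probability-measure-preserving action of $F_n$ has cost $n$, \cite{Gab}. So $\cost(\G)\ge n$ by Proposition~\ref{pr:cost}(1). Apply Lemma~\ref{lem:prune}(1) to a free basis of $F_n$ and to a set $Y$ whose points are far apart in the graph. The columns are large, and $\deg_{\Phi'}(C)=(n-1)|C|+1$. Hence $\cost(\G)=n$, and Theorem~\ref{th:rank} applies.
\end{proof}

Finally, a group $G$ of homeomorphisms of $X$ is \emph{vigorous} if, for every clopen set $W$ and all proper non-empty clopen subsets $U,V$ of $W$, some element of $G$ supported in $W$ maps $U$ into $V$. Its groupoid of germs $\G$ is then minimal, has comparison, and has no invariant measure. If $G$ is simple, then $G=\A(\G)$, see \cite[Theorem~4.18]{BEH} and \cite[Section~2.2]{BDHH}. If $G$ is also finitely generated, then $\G$ is expansive, because the translates of any proper non-empty clopen set separate points. Theorem~\ref{th:spread}(2) gives the following.

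\begin{corollary}
Every finitely generated simple vigorous group, in particular Thompson's group $V$, has infinite uniform spread.
\end{corollary}

\end{document}
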